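\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assu}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\br}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\tc}{\tau_{\mathrm{cov}}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Local times and cover times of stochastic processes\\associated with resistance forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For resistance forms converging in the Gromov-Hausdorff-vague topology, we give necessary and sufficient conditions for the associated processes and their local times to converge. The known volume doubling and metric entropy hypotheses are replaced by equicontinuity of the Gaussian free fields. We also prove that, whenever the local times are jointly continuous, the cover time is the infimum of the times at which they are everywhere positive, as conjectured by Andriopoulos, Croydon, Margarint and M\'enard. It follows that, for compact spaces with continuous free fields, the same equicontinuity is necessary and sufficient for convergence of cover times. Applications include cover time scaling limits for the Sierpi\'nski gasket and critical random graphs.
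\end{abstract}

\section{Introduction}

The scaling limit of a random walk on a tree, a low-dimensional fractal or a critical random graph can often be identified from the limits of effective resistance and volume. Croydon, Hambly and Kumagai \cite[Theorem 1.3]{CHK} proved that convergence of measured resistance metric spaces implies convergence of the associated processes, together with equicontinuity and convergence of their local times, under a uniform volume doubling (UVD) condition. For the processes alone, Croydon \cite{C18} weakened UVD to a non-explosion condition. For the local times, the most general result we know of is due to Noda \cite{Noda}, who assumes non-explosion and a bound on metric entropy. Our purpose is to determine the exact condition for local time convergence, and to show that it also governs the cover time.

We work in the framework of \cite{CHK,C18}. Write $\bF$ for the class of quadruples $(F,R,\mu,\rho)$ in which $R$ is a resistance metric on $F$ whose closed bounded sets are compact, $\mu$ is a locally finite Borel measure of full support, $\rho\in F$, the resistance form is regular, and the induced Dirichlet form on $L^2(F,\mu)$ is recurrent. Each element carries a Hunt process $((X_t)_{t\geq0},(P_x)_{x\in F})$ with local times $(L_t(x))_{x\in F,t\geq 0}$. Unless we say otherwise, $X$ starts from $\rho$. Open balls are denoted by $B(x,r)$, the closure of $B(\rho,r)$ by $F^{(r)}$, and the restriction of $\mu$ to this set by $\mu^{(r)}$. Objects belonging to the $n$th space of a sequence carry an index $n$.

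\begin{assu}\label{a1}
The sequence $(F_n,R_n,\mu_n,\rho_n)_{n\geq1}$ in $\bF$ converges to $(F,R,\mu,\rho)\in\bF$ in the Gromov-Hausdorff-vague topology. As in \cite[Lemma 2.7]{C18}, the spaces are isometrically embedded in a metric space $(M,d_M)$ with compact closed balls, so that $\rho_n\to\rho$ and, for almost every $r$, $F_n^{(r)}\to F^{(r)}$ in the Hausdorff distance and $\mu_n^{(r)}\to\mu^{(r)}$ weakly.
\end{assu}

The \emph{Gaussian free field} on $F$ is the centred Gaussian process $\gamma$ with $\gamma(\rho)=0$ and $\bE(\gamma(x)-\gamma(y))^2=R(x,y)$. For non-empty $A\subseteq F$, set
\[m(A):=\sup\Big\{\bE\max_{x\in V}\gamma(x):\ V\subseteq A\text{ finite and non-empty}\Big\}.\]
This quantity depends on neither $\mu$ nor $\rho$.

\begin{defn}
A sequence in $\bF$ satisfies the \emph{non-explosion} condition if
\begin{equation}\tag{NE}
\lim_{r\to\infty}\liminf_{n\to\infty}R_n\left(\rho_n,B_n(\rho_n,r)^c\right)=\infty,
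\end{equation}
where the resistance to the empty set is infinite. It satisfies \emph{Gaussian equicontinuity} if
\begin{equation}\tag{GE}
\lim_{\delta\to0}\sup_{n\geq1}\sup_{x\in F_n^{(r)}}m_n\left(B_n(x,\delta)\right)=0,\qquad\forall r>0.
\end{equation}
\end{defn}

Condition (GE) can be expressed in purely metric terms. By the majorising measure theorem \cite{Tal}, for bounded $A$ the quantity $m(A)$ is comparable, up to universal constants, with
\[\inf_{\pi}\sup_{x\in A}\int_0^\infty\Big(\frac1s\log\frac1{\pi(B(x,s))}\Big)^{1/2}ds,\]
where $\pi$ ranges over probability measures on $A$. Our first result shows that (NE) and (GE) are the optimal replacement for UVD.

\begin{thm}\label{main1}
Suppose Assumption \ref{a1} holds.

\noindent(a) We have $X^n\to X$ in distribution in the Skorohod space $D(\br_+,M)$ if and only if {\rm(NE)} holds.

\noindent(b) Assume {\rm(NE)}, and couple the processes so that $X^n\to X$ almost surely. If $x_n\in F_n$ converge to $x\in F$, then $L^n_\cdot(x_n)\to L_\cdot(x)$ in probability in $C(\br_+,\br)$. Moreover, the following are equivalent.
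\begin{itemize}
\item[(i)] Condition {\rm(GE)} holds.
\item[(ii)] Each $L^n$ has a jointly continuous version and, for all $r,T,\varepsilon>0$,
\[\lim_{\delta\to0}\sup_{n\geq1}P\bigg(\sup_{t\leq T}\sup_{x,y\in F_n^{(r)}:\,R_n(x,y)\leq\delta}|L^n_t(x)-L^n_t(y)|>\varepsilon\bigg)=0.\]
\item[(iii)] Each $L^n$ and $L$ have jointly continuous versions and, for all $r,T>0$ and every sequence $\delta_n\to0$,
\[\sup_{t\leq T}\ \sup_{x\in F_n^{(r)},\,y\in F:\,d_M(x,y)\leq\delta_n}|L^n_t(x)-L_t(y)|\to0\qquad\text{in probability.}\]
\end{itemize}
\end{thm}

The sufficiency of (NE) in part (a) is Croydon's theorem, which we use rather than reprove. In terms of covering numbers $N(s)$, Noda's hypothesis requires $\log N(s)\leq Cs^{-\alpha}$ for some $\alpha<1/2$. Condition (GE) allows every $\alpha<1$, and it can fail when $\alpha=1$ (Example \ref{ex1}).

Write $\bF^*$ for the class of elements of $\bF$ whose free field has a continuous version. Applied to a constant sequence, Theorem \ref{main1} recovers the known fact that these are exactly the spaces with jointly continuous local times (see Marcus and Rosen \cite{MR92}, and \cite{Noda} for the present setting). On such spaces we always use the continuous versions.

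Even uniform convergence of local times does not immediately give convergence of the \emph{cover time}
\[\tc:=\inf\{t\geq0:\ X_{[0,t]}=F\},\qquad\text{where } X_{[0,t]}:=\{X_s:\ s\leq t\}.\]
The obstacle, pointed out in \cite[Remark 7.4]{C15}, is that a process might cover the space while leaving exceptional points with zero local time. Andriopoulos, Croydon, Margarint and M\'enard \cite{ACMM} ruled this out for the Brownian continuum random tree (see \cite{Perc} for a recent application of their work). In \cite[Problem 1]{ACMM} they conjectured the same for every compact space satisfying Noda's entropy condition, naming nested fractals and the Sierpi\'nski carpet as open cases. We prove this assuming only that the local times are continuous.

\begin{thm}\label{main2}
Let $(F,R,\mu,\rho)\in\bF^*$, and let $K\subseteq F$ be compact and non-empty. Then, almost surely,
\[\inf\big\{t:\ K\subseteq\overline{X_{[0,t]}}\big\}=\inf\big\{t:\ K\subseteq X_{[0,t]}\big\}=\inf\Big\{t:\ \min_{x\in K}L_t(x)>0\Big\}<\infty.\]
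\end{thm}

This leads to an exact criterion for cover times. Note that every finite space belongs to $\bF^*$.

\begin{thm}\label{main3}
Suppose Assumption \ref{a1} holds, all the spaces (including the limit) are compact and in $\bF^*$, and $F_n\to F$ in the Hausdorff distance. Then $\tc^n\to\tc$ in distribution if and only if {\rm(GE)} holds. In that case, the convergence is joint with that of Theorem \ref{main1}, and all moments converge.
\end{thm}

Our main tool is the generalised second Ray-Knight theorem \cite{EKMRS}, in the signed form that originates with Lupu \cite{Lupu,LST}. Isomorphism theorems were brought to the study of cover times by Ding, Lee and Peres \cite{DLP}, and Zhai \cite{Zhai} used a signed version to prove concentration when hitting times are negligible compared with the cover time. The necessity of (GE) for local times adapts to sequences the idea, from \cite{MR92}, of comparing oscillations on the two sides of an isomorphism. For Theorem \ref{main2}, we condition on a countable dense set having been covered, and obtain two descriptions of the zero set of the local times. The signed isomorphism shows that this set is finite. A loop decomposition and the FKG inequality show that it is either empty or infinite.

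After the preliminaries of Section \ref{s2}, Theorems \ref{main1}, \ref{main2} and \ref{main3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}, respectively. Section \ref{s6} contains examples. One of these is simple random walk on the $n$th level Sierpi\'nski gasket graph, whose cover time, divided by $5^n$, is shown to converge in distribution.

\section{Preliminaries}\label{s2}

\subsection{Local times and finite traces}

Fix $(F,R,\mu,\rho)\in\bF$. Put $\sigma_A:=\inf\{t\geq0:X_t\in A\}$, $\sigma_x:=\sigma_{\{x\}}$ and $\tau_x(u):=\inf\{t:L_t(x)>u\}$. We use the following facts, for which see \cite{CHK,C18,Kig,MR06}.
\begin{itemize}
\item[(P1)] The local times are jointly measurable, and $\int_0^tf(X_s)ds=\int_FfL_t\,d\mu$ for all $t$ and measurable $f\geq0$, almost surely. For fixed $x$, $L_\cdot(x)$ is a continuous additive functional. Almost surely, $\sigma_x<\infty$, $L_t(x)>0$ exactly when $t>\sigma_x$, and $L_t(x)\to\infty$.
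\item[(P2)] If $A$ is closed and non-empty and $x\notin A$, then under $P_x$ the variable $L_{\sigma_A}(x)$ is exponential with mean $R(x,A)$.
\item[(P3)] For finite $V\subseteq F$, the trace of the resistance form on $V$ is the energy of a connected network with conductances $c(x,y)$ and effective resistance $R|_{V\times V}$. The time-change $Y$ of $X$ by $\sum_{x\in V}L_t(x)$ is the Markov chain with jump rates $c(x,y)$, and its occupation times are the time-changed local times of $X$ on $V$.
\end{itemize}

In the setting of (P3), write $\Delta f(x):=\sum_yc(x,y)(f(x)-f(y))$, and let $\Delta_A$ be the principal submatrix of $\Delta$ indexed by $A\subseteq V$. If $\rho\in V$, then the covariance
\[g(x,y):=\bE\gamma(x)\gamma(y)=\tfrac12\big(R(\rho,x)+R(\rho,y)-R(x,y)\big)\]
satisfies $\Delta g(x,\cdot)=\mathbf 1_x-\mathbf 1_\rho$, and its restriction to $V\setminus\{\rho\}$ is $\Delta_{V\setminus\{\rho\}}^{-1}$.

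By (P3), the signed Ray-Knight theorem for finite networks takes the following form.

\begin{thm}[{\cite[Theorem 8]{LST}}]\label{rk}
Let $V\ni\rho$ be finite and $u>0$. Let $\ell:=L_{\tau_\rho(u)}$ under $P_\rho$, and let $\gamma$ be an independent free field. On an extension of the probability space there is a field $(\psi(x))_{x\in V}$, distributed as $(\gamma(x)+\sqrt{2u})_{x\in V}$, such that, for all $x\in V$,
\[\psi(x)^2=2\ell(x)+\gamma(x)^2,\qquad\text{and}\qquad\ell(x)>0\ \Rightarrow\ \psi(x)>0.\]
\end{thm}

The theorem applies with any other root $z$, the free field then being $\gamma-\gamma(z)$.

\subsection{Gaussian estimates}

We take standard facts on Gaussian processes from \cite{Bog,LT}. In particular, if $\xi$ is the maximum of finitely many centred, jointly Gaussian variables of variance at most $s$, then $\operatorname{Var}\xi\leq s$ and $\bE e^{\theta(\xi-\bE\xi)}\leq e^{\theta^2s/2}$. Hence, for $N$ such variables,
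\begin{equation}\label{maxbd}
\bE\max_{i\leq N}\xi_i\leq\max_{i\leq N}\bE\xi_i+\sqrt{2s\log N}.
\end{equation}
For $A\subseteq F$, define
\[\osc_{A,\delta}f:=\sup_{x,y\in A:\,R(x,y)\leq\delta}|f(x)-f(y)|,\qquad w(A,\delta):=\sup_{V\subseteq A\text{ finite}}\bE\osc_{V,\delta}\gamma.\]
The free field has a continuous version if and only if $w(F^{(r)},\delta)\to0$ as $\delta\to0$, for every $r$.

\begin{lemma}\label{gauss}
Under Assumption \ref{a1} and {\rm(GE)}, for every $r>0$,
\[\sup_nm_n(F_n^{(r)})<\infty,\qquad\lim_{\delta\to0}\sup_nw_n(F_n^{(r)},\delta)=0.\]
Moreover, the constant sequence equal to $(F,R,\mu,\rho)$ satisfies {\rm(GE)}.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$, and set $h:=\sup_n\sup_{x\in F_n^{(r)}}m_n(B_n(x,2\varepsilon))$. By Assumption \ref{a1}, there is an $N$ such that each $F_n^{(r)}$ is covered by $N$ balls of radius $\varepsilon$ centred in it. For $\delta\leq\varepsilon$, any two points of $F_n^{(r)}$ within distance $\delta$ lie in one of the doubled balls. Thus \eqref{maxbd} gives
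\[m_n(F_n^{(r)})\leq h+\sqrt{2r\log N},\qquad w_n(F_n^{(r)},\delta)\leq2h+\sqrt{2\delta\log N}.\]
The first two claims follow on letting $\delta\to0$ and then $\varepsilon\to0$.

For the last claim, take $x\in F^{(r)}$ and a finite $V\subseteq B(x,\delta)$, and approximate them by $x_n\in F_n$ and $V_n\subseteq F_n$. For large $n$, we have $x_n\in F_n^{(r+1)}$ and $V_n\subseteq B_n(x_n,\delta)$. As the covariances converge, $m_n(V_n)\to m(V)$, and so the bounds of (GE) pass to the limit.
\end{proof}

Since $m(B(x,\delta))\leq w(F^{(r+1)},\delta)$ for $x\in F^{(r)}$ and $\delta<1$, the lemma shows that a space is in $\bF^*$ if and only if the corresponding constant sequence satisfies (GE).

\section{Convergence of local times}\label{s3}

\subsection{A maximal inequality}

\begin{lemma}\label{maxlem}
There is a universal constant $C$ such that, for all $(F,R,\mu,\rho)\in\bF$, all finite $V\ni\rho$ and all $u,\delta>0$,
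\[E_\rho\sup_{t\leq\tau_\rho(u)}\osc_{V,\delta}L_t\leq\delta+C\big(\sqrt u+m(V)\big)w(V,\delta).\]
\end{lemma}
\begin{proof}
By (P3), we may work with the chain $Y$ on $V$. Write $\tau:=\tau_\rho(u)$ and $\ell:=L_\tau$. For $x,y\in V$ with $R(x,y)\leq\delta$, the function $f:=g(x,\cdot)-g(y,\cdot)$ satisfies $\Delta f=\mathbf 1_x-\mathbf 1_y$, $f(\rho)=0$ and, by the triangle inequality, $|f|\leq\delta$. Therefore
\[N^{x,y}_t:=f(Y_{t\wedge\tau})+L_{t\wedge\tau}(x)-L_{t\wedge\tau}(y)\]
is a martingale with terminal value $\ell(x)-\ell(y)$. It is bounded in $L^2$, by Theorem \ref{rk}. Doob's inequality for the submartingale $\max_{x,y}|N_t^{x,y}|$ bounds the expectation in the statement by $\delta+2\|\osc_{V,\delta}\ell\|_2$.

Writing $\ell=\frac12\psi^2-\frac12\gamma^2$ as in Theorem \ref{rk}, and applying Cauchy-Schwarz, we obtain
\[\|\osc_{V,\delta}\ell\|_2\leq2\Big(\sqrt{2u}+\big\|\max_V|\gamma|\big\|_4\Big)\|\osc_{V,\delta}\gamma\|_4.\]
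The $L^4$ and $L^1$ norms of a seminorm of a centred Gaussian vector are universally comparable, and $\bE\max_V|\gamma|\leq2m(V)$ because $\gamma(\rho)=0$. The result follows.
\end{proof}

Taking $V=\{\rho,x,y\}$ and $\delta=R(x,y)$, we find a constant $C_r$, depending only on $r$, such that
\begin{equation}\label{two}
E_\rho\sup_{t\leq\tau_\rho(u)}|L_t(x)-L_t(y)|\leq C_r(1+\sqrt u)\sqrt{R(x,y)},\qquad\forall x,y\in F^{(r)}.
\end{equation}

\subsection{Pointwise convergence}

The next proof uses the averaging argument of \cite[Section 3.3]{CHK}, with \eqref{two} in place of equicontinuity.

\begin{propn}\label{ptwise}
Suppose Assumption \ref{a1} holds and $X^n\to X$ almost surely in $D(\br_+,M)$. Then, for every $T$,
\begin{equation}\label{tautight}
\lim_{u\to\infty}\sup_nP\big(\tau^n_{\rho_n}(u)\leq T\big)=0.
\end{equation}
Moreover, if $x_n\in F_n$ converge to $x\in F$, then $L^n_\cdot(x_n)\to L_\cdot(x)$ in probability in $C(\br_+,\br)$.
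\end{propn}
\begin{proof}
For $\delta\in(0,1]$, let $f_\delta:=(\delta-d_M(x,\cdot))^+$ and
\[I^{n,\delta}_t:=\frac{\int_0^tf_\delta(X^n_s)ds}{\int f_\delta\,d\mu_n},\]
and define $I^\delta$ from $X$ and $\mu$ in the same way. The denominators converge to $\int f_\delta\,d\mu>0$, and $X^n_s\to X_s$ for all but countably many $s$. So $I^{n,\delta}\to I^\delta$ locally uniformly, almost surely. By (P1), $I^{n,\delta}_t$ is an average of $L^n_t$ over $B_n(x_n,2\delta)$ when $n$ is large. Hence \eqref{two} gives
\begin{equation}\label{avg}
\limsup_{n\to\infty}E\sup_{t\leq\tau^n_{\rho_n}(u)}|I^{n,\delta}_t-L^n_t(x_n)|\leq C(1+\sqrt u)\sqrt\delta,
\end{equation}
with $C$ depending only on $R(\rho,x)$. The same bound holds for the limiting process.

Now take $x_n=\rho_n$ and $\delta=1$. For some constant $c$ and all large $n$, we have $I^{n,1}_t\leq ct$. On $\{\tau^n_{\rho_n}(u)\leq T\}$, the supremum in \eqref{avg} is thus at least $u-cT$. Markov's inequality yields \eqref{tautight} with $\limsup_n$ in place of $\sup_n$. This suffices, since $\tau^n_{\rho_n}(u)\to\infty$ as $u\to\infty$ for each $n$. The second claim follows from \eqref{tautight} and \eqref{avg} by sending $n\to\infty$, $\delta\to0$ and $u\to\infty$, in that order.
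\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(a)]
That (NE) implies $X^n\to X$ is \cite[Theorem 1.2]{C18}, which is proved there for embeddings as in Assumption \ref{a1}.

Conversely, suppose $X^n\to X$, and use Skorohod's representation to make the convergence almost sure. Given $b>0$, choose $T$ with $P(L_T(\rho)>b)>3/4$. By tightness, there is an $r$ such that $X^n$ stays in $B_n(\rho_n,r)$ up to time $T$ with probability at least $3/4$, for every $n$. By Proposition \ref{ptwise}, for large $n$ the local time at $\rho_n$ accumulated before leaving this ball exceeds $b$ with probability at least $1/2$. Then (P2) gives $\liminf_nR_n(\rho_n,B_n(\rho_n,r)^c)\geq b/2$, which proves (NE).
\end{proof}

\subsection{Uniform convergence}

\begin{proof}[Proof of Theorem \ref{main1}(b)]
The first assertion is contained in Proposition \ref{ptwise}.

\emph{(i) implies (ii).} Let $D_n\ni\rho_n$ be countable and dense in $F_n$. By Lemmas \ref{gauss} and \ref{maxlem}, monotone convergence and \eqref{tautight}, the limit in (ii) holds with $F_n^{(r)}$ replaced by $D_n\cap F_n^{(r)}$. In particular, $x\mapsto L^n_\cdot(x)\in C([0,T])$ is almost surely uniformly continuous on bounded subsets of $D_n$, for every $T$. By \eqref{two}, its continuous extension is a version of $L^n$, and this version satisfies (ii). By the last claim of Lemma \ref{gauss}, the same argument provides a jointly continuous version of $L$.

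\emph{(ii) implies (i).} If (GE) fails, then there are $r,m_0>0$, indices $n_k$, radii $\delta_k\to0$, points $z_k\in F_{n_k}^{(r)}$ and finite sets $V_k$ such that
\begin{equation}\label{fail}
z_k\in V_k\subseteq B_{n_k}(z_k,\delta_k),\qquad a_k:=m_{n_k}(V_k)\geq m_0.
\end{equation}
Passing to a subsequence, we may assume that $z_k$ converges and that $n_k$ is either constant or tends to infinity. Apply Proposition \ref{ptwise}, to a constant sequence in the former case. Since local times diverge in the limiting space, the times $\tau^{n_k}_{z_k}(1/2)$ are tight.

Let $\ell_k$ be the local time accumulated by $X^{n_k}$ between hitting $z_k$ and time $\tau^{n_k}_{z_k}(1/2)$. Writing $o_P(1)$ for terms that vanish in probability, (ii) gives $\max_{V_k}\ell_k\leq\frac12+o_P(1)$. By the strong Markov property, Theorem \ref{rk} with root $z_k$ and $u=1/2$ applies to $\ell_k$. It gives $\psi_k^2=2\ell_k+\gamma_k^2$ on $V_k$, where $\gamma_k$ and $\psi_k-1$ are both free fields pinned at $z_k$. The maximum of such a field over $V_k$ has mean $a_k$ and variance at most $\delta_k$, and so does the maximum of its negative. Therefore
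\[1+a_k+o_P(1)=\max_{V_k}\psi_k\leq\Big(2\max_{V_k}\ell_k+\max_{V_k}\gamma_k^2\Big)^{1/2}\leq\sqrt{1+a_k^2}+o_P(1).\]
This is impossible, because $1+a-\sqrt{1+a^2}$ is positive and increasing for $a>0$, and $a_k\geq m_0$.

\emph{(ii) implies (iii).} By the two implications just proved, $L$ is jointly continuous. Take a finite $\delta$-net $(y_i)$ of $F^{(r+1)}$, and points $y_i^n\in F_n$ with $y_i^n\to y_i$. For large $n$, the supremum in (iii) is at most
\[\sup_{t\leq T}\Big(\osc_{F_n^{(r+2)},2\delta}L^n_t+\max_i|L^n_t(y_i^n)-L_t(y_i)|+\osc_{F^{(r+1)},\delta}L_t\Big).\]
This vanishes in probability as $n\to\infty$ and then $\delta\to0$.

\emph{(iii) implies (ii).} Otherwise, for some $r,T,\varepsilon$, there are $n_k$ and $\eta_k\to0$ along which the probability in (ii), with $\delta=\eta_k$, stays bounded away from zero. Each $L^n$ is continuous, so we may take $n_k$ strictly increasing. Choose $\delta_n\to0$ with $\delta_{n_k}>\eta_k+\sup_{x\in F_{n_k}^{(r)}}d_M(x,F)$. Any two points of $F_{n_k}^{(r)}$ within distance $\eta_k$ are then within $\delta_{n_k}$ of a common point of $F$. So the supremum in (ii) is at most twice that in (iii), a contradiction.
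\end{proof}

\section{Positivity of local times}\label{s4}

Throughout this section, $(F,R,\mu,\rho)\in\bF^*$. Most of the work goes into the following statement.

\begin{propn}\label{key}
Let $D\subseteq F$ be countable and relatively compact, and let $y\in F$ and $u>0$. Then
\[P_\rho\Big(L_{\tau_y(u)}(x)>0\ \text{for all }x\in D,\ \ \inf_{x\in D}L_{\tau_y(u)}(x)=0\Big)=0.\]
\end{propn}

The local times at $\rho$ and $y$ are almost surely positive at time $\tau_y(u)$, so we may assume that $\rho,y\in D$. We first consider $y=\rho$. Let $K:=\overline D$, and choose finite sets $V_k\uparrow D$ containing $\rho$. Write
\[\ell:=L_{\tau_\rho(u)},\qquad Z:=\{x\in K:\ell(x)=0\},\qquad\cC_k:=\{\ell>0\text{ on }V_k\},\qquad\cC:=\bigcap_k\cC_k.\]
Our goal is to show that $Z$ is empty almost surely on $\cC$. Note that $\rho\notin Z$.

\subsection{Finiteness of the zero set}

\begin{lemma}\label{finite}
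We have $E_\rho(\#Z;\,\cC)<\infty$.
\end{lemma}
\begin{proof}
Put $a:=\sqrt{2u}$, and let $\gamma$ be independent of $\ell$. In Theorem \ref{rk} for $V_k$, the field $\psi$ is strictly positive on the event $\cC_k\supseteq\cC$. Hence
\[P\Big(\cC,\ \min_{V_k}(2\ell+\gamma^2)<\varepsilon^2\Big)\leq\bP\Big(0<a+\min_{V_k}\gamma<\varepsilon\Big).\]
Letting $k\to\infty$ and using the continuity of both fields, we obtain
\begin{equation}\label{anti}
P\Big(\cC,\ \min_Z|\gamma|<\varepsilon\Big)\leq\bP\Big(0\leq a+\min_K\gamma\leq\varepsilon\Big),
\end{equation}
where the minimum over the empty set is infinite.

The function $\Theta(s):=\bP(\min_K\gamma\geq-s)$ is log-concave, because Gaussian measures are log-concave. It is positive for $s>0$, because a centred Gaussian measure on $C(K)$ charges every ball about the origin. So $\Theta$ is locally Lipschitz on $(0,\infty)$, and the right-hand side of \eqref{anti} is $O(\varepsilon)$.

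On the other hand, for distinct $x_1,\dots,x_j\in K\setminus\{\rho\}$, the vector $(\gamma(x_i))_{i\leq j}$ is non-degenerate. Any two of the events $\{|\gamma(x_i)|<\varepsilon\}$ thus intersect with probability $O(\varepsilon^2)$, and so
\[\lim_{\varepsilon\to0}\frac1\varepsilon\bP\Big(\min_{i\leq j}|\gamma(x_i)|<\varepsilon\Big)=\sum_{i=1}^j\sqrt{\frac2{\pi R(\rho,x_i)}}\geq cj,\]
where $c>0$ depends only on $K$. Consequently, $\liminf_{\varepsilon\to0}\varepsilon^{-1}P(\min_Z|\gamma|<\varepsilon\mid\ell)\geq c\,\#Z$. To conclude, divide \eqref{anti} by $\varepsilon$ and apply Fatou's lemma.
\end{proof}

\subsection{A loop decomposition}

We next show that, conditionally on $\cC$, the local times contain a squared free field as an independent summand. The telescoping product of Green's functions in the proof is the one familiar from Wilson's algorithm and its connection with loop soups (see \cite{LeJan}). Here, the vertices are taken in the order in which the walk discovers them.

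\begin{lemma}\label{loops}
Suppose $P_\rho(\cC)>0$. There is a random continuous function $\ell':K\to\br_+$, independent of $\gamma$, such that $\ell'+\frac12\gamma^2$ has the law of $\ell|_K$ under $P_\rho(\,\cdot\mid\cC)$.
\end{lemma}
\begin{proof}
Fix $k$. Let $Y$ be the chain on $V_k$ started from $\rho$, and put $U:=V_k\setminus\{\rho\}$. For $A\subseteq U$ and $\lambda:U\to\br_+$, viewed as a diagonal matrix, set $G_A^\lambda:=((\Delta+\lambda)_A)^{-1}$. This is the Green's function of $Y$ killed at rate $\lambda$ and on leaving $A$.

Start the chain from $x\in A$. Let $e$ be its exit time from $A$, and $h\leq e$ the time of its last departure from $x$ up to that time. Summing over the time and the destination of this departure gives, for bounded measurable $H$,
\[E_x\Big(e^{-\int_0^h\lambda(Y_s)ds}H(Y_{h+\cdot})\Big)=G_A^\lambda(x,x)\sum_zc(x,z)E_z\big(H(Y);\ e<\sigma_x\big).\]
Thus the loop $(Y_s)_{s<h}$ is independent of $Y_{h+\cdot}$, and its occupation field has Laplace transform
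\begin{equation}\label{looplap}
\frac{G_A^\lambda(x,x)}{G_A^0(x,x)},\qquad\text{where}\quad G_A^\lambda(x,x)=\frac{\det(\Delta+\lambda)_{A\setminus\{x\}}}{\det(\Delta+\lambda)_A}
\end{equation}
by Cramer's rule.

Now start from $\rho$. List $U$ as $x_1,\dots,x_j$ in order of first visit, with first visit times $s_1<\dots<s_j$, and set $s_{j+1}:=\infty$ and $A_i:=\{x_1,\dots,x_i\}$. Let $e_i$ be the first exit from $A_i$ after $s_i$, and let $h_i$ be the last departure from $x_i$ up to time $e_i$. Then $s_i<h_i\leq e_i\leq s_{i+1}$. The path is therefore a concatenation
\[\beta_0\,\alpha_1\,\beta_1\cdots\alpha_j\,\beta_j,\]
where $\alpha_i$ is the loop run during $[s_i,h_i)$, $\beta_i$ is the path from time $h_i$ to time $s_{i+1}$, and $\beta_0$ is the path up to $s_1$.

The order of discovery is determined by the endpoints of the $\beta_i$. By the strong Markov property at the times $s_i$ and the previous paragraph, the loops $\alpha_i$ are conditionally independent given $\beta:=(\beta_0,\dots,\beta_j)$, with transforms \eqref{looplap} for $(x,A)=(x_i,A_i)$. Their total occupation field $\Lambda$ thus satisfies
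\[E_\rho\Big(e^{-\sum_x\lambda(x)\Lambda(x)}\,\Big|\,\beta\Big)=\prod_{i=1}^j\frac{G^\lambda_{A_i}(x_i,x_i)}{G^0_{A_i}(x_i,x_i)}=\frac{\det\Delta_U}{\det(\Delta+\lambda)_U}.\]
The right-hand side is deterministic, and is the Laplace transform of $\frac12\gamma^2+\frac12\tilde\gamma^2$ for two independent free fields. So $\Lambda$ has this law and is independent of $\beta$.

None of the loops visits $\rho$. Hence $\cC_k$ is, up to a null set, the event that $\beta_0,\dots,\beta_{j-1}$ spend total time at most $u$ at $\rho$. On this event, all the loops are completed by time $\tau_\rho(u)$, and $\ell|_{V_k}-\Lambda$ is a non-negative function of $\beta$. Absorbing $\frac12\tilde\gamma^2$ into that function, we obtain a non-negative field $\ell'_k$ on $V_k$, independent of $\gamma$, such that $\ell'_k+\frac12\gamma^2|_{V_k}$ has the law of $\ell|_{V_k}$ given $\cC_k$.

Finally, $P_\rho(\,\cdot\mid\cC_k)\to P_\rho(\,\cdot\mid\cC)$ in total variation. Extend $\ell'_k$ by zero to $D$. Each coordinate is tight, being dominated in law by the corresponding coordinate of $\ell$ given $\cC_k$. Let $\ell'$ be a subsequential limit in law in $\br_+^D$, taken independent of $\gamma$. Then $\ell'+\frac12\gamma^2$ on $D$ has the law of $\ell|_D$ given $\cC$. Both this sum and $\gamma^2$ are almost surely uniformly continuous on $D$. So $\ell'$ is too, and it extends continuously to $K$.
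\end{proof}

\subsection{Zeros of the free field}

\begin{lemma}\label{zeros}
For every compact $A\subseteq F\setminus\{\rho\}$, the set $Z_A:=\{x\in A:\gamma(x)=0\}$ is almost surely either empty or infinite.
\end{lemma}
\begin{proof}
We begin with a correlation inequality, which is a case of a result of Karlin and Rinott \cite{KR81}. Let $W\subseteq A$ be finite, and let $c$ denote the conductances on $W\cup\{\rho\}$. The density of $(|\gamma(x)|)_{x\in W}$ at $b\in(0,\infty)^W$ is a product of functions of single coordinates, multiplied by
\[S(b):=\sum_{\epsilon\in\{\pm1\}^W}\exp\Big(\frac12\sum_{x\neq y}c(x,y)b_xb_y\epsilon_x\epsilon_y\Big).\]
This is the partition function of a ferromagnetic Ising model, whose expectation we denote by $\langle\cdot\rangle$. For $x\neq y$, Griffiths' inequalities give
\[\frac{\partial^2\log S}{\partial b_x\partial b_y}=c(x,y)\langle\epsilon_x\epsilon_y\rangle+\sum_{z,z'}c(x,z)c(y,z')b_zb_{z'}\big(\langle\epsilon_x\epsilon_z\epsilon_y\epsilon_{z'}\rangle-\langle\epsilon_x\epsilon_z\rangle\langle\epsilon_y\epsilon_{z'}\rangle\big)\geq0.\]
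The density is therefore log-supermodular, and it remains so when some coordinates are fixed. By the FKG inequality for densities \cite{KR80}, decreasing events are positively correlated under each of the resulting conditional laws.

Suppose now that $Z_A$ is finite and non-empty with positive probability. Intersecting $A$ with a suitable member of a countable family of closed balls, we may assume that $\bP(\#Z_A=1)>0$. Choose increasing finite sets $W_k$ whose union is dense in $A$. For $b\in(0,\infty)^{W_k}$, let $Q_{k,b}$ be the law of $\gamma|_A$ given $|\gamma|=b$ on $W_k$. Explicitly, it is the mixture of the usual Gaussian conditional laws over the choices of signs on $W_k$, weighted by the Gaussian density. The event $\{\#Z_A=1\}$ is determined by the values of $|\gamma|$ on $\bigcup_kW_k$. So, by L\'evy's zero-one law, there are $k$ and $b$ such that $Q:=Q_{k,b}$ satisfies
\begin{equation}\label{one}
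Q(\#Z_A=1)>0.9.
\end{equation}

For each fixed $x\in A$ we have $Q(\gamma(x)=0)=0$. Indeed, either $x\in W_k$ and $b_x>0$, or the law of $\gamma(x)$ under $Q$ is a mixture of non-degenerate Gaussians. The distribution of the unique zero on the event \eqref{one} is thus a non-atomic measure of mass greater than $0.9$. It follows that there are disjoint compact sets $A_1,A_2\subseteq A$ with
\[Q\Big(\min_{A_i}|\gamma|=0\Big)>0.4,\qquad i=1,2.\]
These two events are positively correlated under $Q$. To see this, apply the first paragraph to the events $\{\min_{A_i'}|\gamma|<\varepsilon\}$ for finite $A_i'\subseteq A_i$, let the $A_i'$ increase to dense subsets, and then let $\varepsilon\to0$. Hence $Q(\#Z_A\geq2)>0.16$, contradicting \eqref{one}.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose first that $y=\rho$. We may assume that $P_\rho(\cC)>0$. By Lemma \ref{loops}, the conditional law of $Z$ given $\cC$ is that of the zero set of $\gamma$ in the compact set $\{\ell'=0\}$. This set is independent of $\gamma$, and it does not contain $\rho$, since $\ell'(\rho)=u$. By Lemma \ref{zeros}, $Z$ is almost surely empty or infinite on $\cC$. Lemma \ref{finite} excludes the second possibility, as required.

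For $y\neq\rho$, we add an edge of unit conductance between $y$ and $\rho$. That is, we replace the resistance form $\mathcal E$ by
\[\mathcal E'(f,f):=\mathcal E(f,f)+(f(y)-f(\rho))^2,\]
on the same domain. Since $\mathcal E\leq\mathcal E'\leq(1+R(\rho,y))\mathcal E$, this is again a regular and recurrent resistance form, with a metric $R'\leq R$ that is bi-Lipschitz equivalent to $R$. The Sudakov-Fernique inequality shows that its free field is continuous. Thus $(F,R',\mu,y)\in\bF^*$, and the case already proved applies to this space. We mark its objects with primes.

Let $V\subseteq D$ be finite and contain $\rho$ and $y$. The primed chain on $V$ is the original one with additional jumps, at rate one, between $y$ and $\rho$. Start it from $y$, and consider the event that exactly one additional jump occurs by time $\tau'_y(u)$, this jump being from $y$ to $\rho$. Decomposing according to the local time $s$ at $y$ when it occurs, we obtain, for measurable $H\geq0$,
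\[E'_yH\big(L'_{\tau'_y(u)}|_V\big)\geq\int_0^uE\big(e^{-\ell_s(y)-\ell_s(\rho)}H(\ell_s)\big)ds.\]
Here $\ell_s$ is the sum of independent copies of $L_{\tau_y(s)}|_V$ under $P_y$ and $L_{\tau_y(u-s)}|_V$ under $P_\rho$, and the exponential factor accounts for the absence of other additional jumps. By the strong Markov property at $\tau_y(u-s)$, the field $\ell_s$ has the law of $L_{\tau_y(u)}|_V$ under $P_\rho$, whatever the value of $s$. So
\[E'_yH\big(L'_{\tau'_y(u)}|_V\big)\geq ue^{-u}E_\rho\Big(e^{-L_{\tau_y(u)}(\rho)}H\big(L_{\tau_y(u)}|_V\big)\Big).\]
By a monotone class argument, this inequality extends from $V$ to $D$. Taking $H$ to be the indicator of $\{f\in\br_+^D:f>0,\ \inf f=0\}$ makes the left-hand side zero, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Denote the three infima, from left to right, by $T_1$, $T_2$ and $T_3$. Clearly $T_1\leq T_2$.

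By (P1), continuity and the full support of $\mu$, we have $L_t(x)=L_s(x)$ whenever $x\notin\overline{X_{[s,t]}}$. Thus, simultaneously for all $x$, the measure $dL_s(x)$ is carried by $\{s:x\in\{X_{s-},X_s\}\}$. This measure has no atoms, and $X$ has only countably many jumps. So $L_t(x)>0$ implies $x\in X_{[0,t]}$, which gives $T_2\leq T_3$.

For each $x\in K$, continuity provides a ball about $x$ on which $L_{\tau_x(1)}$ is strictly positive with positive $P_x$-probability. The increments of $L$ between the times $\tau_x(j)$, $j\geq1$, are independent and have this law. So $L_t$ is eventually positive on the ball, almost surely. Finitely many such balls cover $K$, and hence $T_3<\infty$.

It remains to show that $T_3\leq T_1$. Fix countable dense sets $D\subseteq K$ and $D'\subseteq F$. For fixed $x$, quasi-left-continuity, applied to the entrance times of balls shrinking to $x$, shows that $\inf\{t:x\in\overline{X_{[0,t]}}\}=\sigma_x$ almost surely. By (P1), it follows that, almost surely, $L_t>0$ on $D$ for every $t>T_1$.

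On the event $\{T_1<T_3\}$, pick $T_1<s<t<T_3$. Since $\int(L_t-L_s)d\mu=t-s>0$, there are $y\in D'$ and a rational $u$ with $L_s(y)<u<L_t(y)$. Then $T_1<\tau_y(u)<T_3$, so $L_{\tau_y(u)}$ is positive on $D$ and has infimum zero there. By Proposition \ref{key}, each of these countably many possibilities has probability zero.
\end{proof}

\section{Convergence of cover times}\label{s5}

Given Theorem \ref{main2}, sufficiency in Theorem \ref{main3} follows the route set out in \cite{C15,ACMM}. For necessity, we need to know that the limiting space can be covered using arbitrarily little local time at any given point.

\begin{lemma}\label{small}
If $(F,R,\mu,\rho)\in\bF^*$ is compact, then $P_\rho(L_{\tc}(z)<u)>0$ for all $z\in F$ and $u>0$.
\end{lemma}
\begin{proof}
By the strong Markov property at $\sigma_z$ and Theorem \ref{main2}, it suffices to show that $P_z(\min_FL_{\tau_z(2v)}>0)>0$ for every $v>0$. By continuity, there is an $s>0$ such that $L_{\tau_z(v)}>0$ on $B(z,s)$ with positive $P_z$-probability.

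Let $K:=F\setminus B(z,s)$, which we may suppose is non-empty. Only excursions from $z$ that leave $B(z,s/2)$ contribute to the local times on $K$, and these arrive at a finite rate. Hence $(L_{\tau_z(v')}|_K)_{v'\geq0}$ is a compound Poisson process, and so its marginal laws for $v'>0$ all have the same null sets. By Theorem \ref{main2}, it is eventually strictly positive on $K$. Therefore $P_z(\min_KL_{\tau_z(v)}>0)>0$. Since $L_{\tau_z(2v)}$ is a sum of two independent copies of $L_{\tau_z(v)}$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The diameters are bounded, so (NE) holds, and we can couple the processes so that $X^n\to X$ almost surely. If $t<t'<\tc$, then Theorem \ref{main2} provides a point $x\in F\setminus\overline{X_{[0,t']}}$. For large $n$, the set $X^n_{[0,t]}$ avoids a fixed neighbourhood of $x$ in $M$, whereas $F_n$ meets that neighbourhood. Thus
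\begin{equation}\label{lsc}
\liminf_{n\to\infty}\tc^n\geq\tc\qquad\text{almost surely.}
\end{equation}

\emph{Sufficiency.} Assume (GE). On $\{\tc<t\}$ we have $\min_FL_t>0$, by Theorem \ref{main2}. Theorem \ref{main1}(b)(iii) then gives $P(\tc<t,\ \min_{F_n}L^n_t=0)\to0$, and so $P(\tc<t<\tc^n)\to0$ for every $t$. Together with \eqref{lsc}, this shows that $\tc^n\to\tc$ in probability.

In the present setting, (GE) does not depend on the roots, so the same conclusion holds along any convergent subsequence of starting points. By compactness, there is a $T$ with $\sup_{x\in F_n}P^n_x(\tc^n>T)\leq1/2$ for all large $n$. The Markov property yields $P(\tc^n>jT)\leq2^{-j}$ for such $n$, and convergence of moments follows.

\emph{Necessity.} Suppose $\tc^n\to\tc$ in distribution. By \eqref{lsc}, $E(\arctan\tc-\arctan\tc^n)^+\to0$. Since also $E\arctan\tc^n\to E\arctan\tc$, the cover times converge in probability.

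If (GE) fails, choose $n_k$, $z_k$, $\delta_k$ and $V_k$ as in \eqref{fail}. Each $F_n$ is in $\bF^*$, so $n_k\to\infty$, and we may assume that $z_k\to z\in F$. Set $u:=m_0^2/16$. Working in $F_{n_k}$ and suppressing this index, let
\[p_k(y):=P_y\Big(\min_{V_k}L_{\tau_{z_k}(u)}>0\Big).\]
Let $y\in V_k$, and start the process from $z_k$. By (P2), it reaches $y$ before accumulating local time $u$ at $z_k$ with probability at least $1-e^{-u/\delta_k}$. The strong Markov property, Theorem \ref{rk} with root $z_k$, and Chebyshev's inequality then give
\[(1-e^{-u/\delta_k})p_k(y)\leq P_{z_k}\Big(\min_{V_k}L_{\tau_{z_k}(2u)}>0\Big)\leq\bP\Big(\min_{V_k}\big(\gamma-\gamma(z_k)\big)>-\frac{m_0}2\Big)\leq\frac{4\delta_k}{m_0^2}.\]
Applying the strong Markov property at $\sigma_{V_k}$, we deduce that $p_k(\rho_{n_k})\leq\max_{y\in V_k}p_k(y)\to0$. By Theorem \ref{main2}, with probability tending to one the cover time is therefore at least $\tau_{z_k}(u)$, in which case
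\[L^{n_k}_{\tc^{n_k}}(z_k)\geq u.\]
By Proposition \ref{ptwise}, the left-hand side converges in probability to $L_{\tc}(z)$. So $L_{\tc}(z)\geq u$ almost surely, which contradicts Lemma \ref{small}.
\end{proof}

The following version for random spaces is convenient in applications.

\begin{cor}\label{random}
Let $(F_n,R_n,\mu_n,\rho_n)$ be random finite spaces that converge in distribution, in the pointed Gromov-Hausdorff-Prohorov topology, to a random compact element of $\bF$. Suppose that
\[\lim_{\delta\to0}\limsup_{n\to\infty}\mathbb P\Big(\max_{x\in F_n}m_n(B_n(x,\delta))>\varepsilon\Big)=0,\qquad\forall\varepsilon>0.\]
Then the limit is almost surely in $\bF^*$, and $\tc^n\to\tc$ in distribution under the annealed laws.
\end{cor}
\begin{proof}
Put $h_n(j):=\max_xm_n(B_n(x,1/j))$. Every subsequence has a further subsequence along which the spaces converge in distribution jointly with $h_n\in[0,\infty]^{\mathbb N}$. By Skorohod's representation, we may take this convergence to be almost sure. The limit $h(j)$ is non-increasing in $j$ and tends to zero in probability, hence almost surely. As each $F_n$ is finite, (GE) holds almost surely along the subsequence. Now apply Lemma \ref{gauss}, Theorem \ref{main3} and dominated convergence.
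\end{proof}

\section{Examples}\label{s6}

\begin{example}[Metric entropy]\label{ex1}
Let $N_n^{(r)}(s)$ be the number of closed balls of radius $s$ needed to cover $F_n^{(r)}$. By Dudley's bound, (GE) holds if
\[\lim_{\delta\to0}\sup_n\int_0^\delta\sqrt{s^{-1}\log N_n^{(r)}(s)}\,ds=0,\qquad\forall r>0.\]
In particular, it is enough that $\log N_n^{(r)}(s)\leq C_rs^{-\alpha}$ for $s\leq1$ and some $\alpha<1$. Under UVD, the covering numbers are polynomial and (NE) holds (see \cite[Remark 1.3(b)]{C18}). The hypothesis of \cite{Noda} is that, for some $\alpha<1/2$, the series $\sum_kN_n^{(r)}(2^{-k})^2\exp(-2^{\alpha k})$ converges uniformly in $n$. Both settings are thus covered.

To see the threshold, let $F_n$ be a star with $n$ leaves, edge resistances $r_n\to0$, and any probability measure of full support. The limit is a single point, and $m_n(F_n)\sim\sqrt{2r_n\log n}$. So (GE) holds if and only if $r_n\log n\to0$. When $r_n=(\log n)^{-3/2}$, the local times and cover times converge to those of the limit, although the hypothesis of \cite{Noda} fails. When $r_n=1/\log n$, neither convergence holds, although $\log N_n^{(r)}(s)\leq2/s$.
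\end{example}

\begin{example}[Fractal graphs]
Let $G_n=(V_n,E_n)$ be finite connected graphs. Equip $V_n$ with $a_n$ times the effective resistance, and with the probability measure proportional to degree. Then $X^n$ is simple random walk with steps taken at rate $2|E_n|/a_n$. Suppose that this rate diverges, that the spaces converge as in Theorem \ref{main3}, and that (GE) holds. By the law of large numbers, the cover time $\tc(G_n)$ of the discrete-time walk satisfies
\[\frac{a_n}{2|E_n|}\tc(G_n)\to\tc\qquad\text{in distribution.}\]
For the Sierpi\'nski gasket graphs, with convergent starting points, the spaces converge and satisfy UVD with $a_n=(3/5)^n$ (see \cite[Section 4]{CHK}), and $|E_n|=3^{n+1}$. Hence $5^{-n}\tc(G_n)$ converges in distribution to a constant multiple of the cover time of Brownian motion on the gasket, which settles the question raised in \cite[Remark 7.4]{C15}. Theorem \ref{main2} likewise applies to Brownian motion on nested fractals and on the two-dimensional Sierpi\'nski carpet, whose covering numbers are polynomial.
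\end{example}

\begin{example}[Critical random graphs]
Noda \cite{Noda} verified Gromov-Hausdorff-Prohorov convergence in the resistance metric, together with an in-probability form of his entropy condition, for several random models. These include conditioned critical Galton-Watson trees (also in infinite variance cases), the critical Erd\H{o}s-R\'enyi graph, the critical configuration model and a random recursive Sierpi\'nski gasket. By Dudley's bound, that condition implies the hypothesis of Corollary \ref{random}. For each of these models, under the assumptions and scalings of \cite{Noda}, the cover time of the walk therefore converges in distribution to that of the limiting process.
\end{example}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ACMM}
G.~Andriopoulos, D.~A. Croydon, V.~Margarint, and L.~M\'enard, \emph{On the cover time of Brownian motion on the Brownian continuum random tree}, arXiv:2410.03922.

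\bibitem{Bog}
V.~I. Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.

\bibitem{C15}
D.~A. Croydon, \emph{Moduli of continuity of local times of random walks on graphs in terms of the resistance metric}, Trans. London Math. Soc. \textbf{2} (2015), 57--79.

\bibitem{C18}
D.~A. Croydon, \emph{Scaling limits of stochastic processes associated with resistance forms}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018), 1939--1968.

\bibitem{CHK}
D.~A. Croydon, B.~M. Hambly, and T.~Kumagai, \emph{Time-changes of stochastic processes associated with resistance forms}, Electron. J. Probab. \textbf{22} (2017), no.~82.

\bibitem{DLP}
J.~Ding, J.~R. Lee, and Y.~Peres, \emph{Cover times, blanket times, and majorizing measures}, Ann. of Math. \textbf{175} (2012), 1409--1471.

\bibitem{EKMRS}
N.~Eisenbaum, H.~Kaspi, M.~B. Marcus, J.~Rosen, and Z.~Shi, \emph{A Ray-Knight theorem for symmetric Markov processes}, Ann. Probab. \textbf{28} (2000), 1781--1796.

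\bibitem{KR80}
S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. \textbf{10} (1980), 467--498.

\bibitem{KR81}
S.~Karlin and Y.~Rinott, \emph{Total positivity properties of absolute value multinormal variables with applications to confidence interval estimates and related probabilistic inequalities}, Ann. Statist. \textbf{9} (1981), 1035--1049.

\bibitem{Kig}
J.~Kigami, \emph{Resistance forms, quasisymmetric maps and heat kernel estimates}, Mem. Amer. Math. Soc. \textbf{216} (2012), no.~1015.

\bibitem{LT}
M.~Ledoux and M.~Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.

\bibitem{LeJan}
Y.~Le~Jan, \emph{Markov paths, loops and fields}, Lecture Notes in Math., vol.~2026, Springer, 2011.

\bibitem{Lupu}
T.~Lupu, \emph{From loop clusters and random interlacements to the free field}, Ann. Probab. \textbf{44} (2016), 2117--2146.

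\bibitem{LST}
T.~Lupu, C.~Sabot, and P.~Tarr\`es, \emph{Inverting the coupling of the signed Gaussian free field with a loop-soup}, Electron. J. Probab. \textbf{24} (2019), no.~70; arXiv:1701.01092.

\bibitem{MR92}
M.~B. Marcus and J.~Rosen, \emph{Sample path properties of the local times of strongly symmetric Markov processes via Gaussian processes}, Ann. Probab. \textbf{20} (1992), 1603--1684.

\bibitem{MR06}
M.~B. Marcus and J.~Rosen, \emph{Markov processes, Gaussian processes, and local times}, Cambridge University Press, 2006.

\bibitem{Noda}
R.~Noda, \emph{Convergence of local times of stochastic processes associated with resistance forms}, arXiv:2305.13224.

\bibitem{Perc}
\emph{Scaling limits of random walks on critical percolation clusters}, preprint, arXiv:2612.14042.

\bibitem{Tal}
M.~Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. \textbf{159} (1987), 99--149.

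\bibitem{Zhai}
A.~Zhai, \emph{Exponential concentration of cover times}, Electron. J. Probab. \textbf{23} (2018), no.~32.

\end{thebibliography}
\end{document}
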